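\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Ad}{Ad}

\title{The local limit theorem on Lie groups of contracting type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the local limit problem for compactly supported measures on a class
of amenable Lie groups of exponential growth. The class contains the affine
group of the line, the similarity groups, the groups of invertible triangular
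matrices, and the minimal parabolic subgroups of linear semisimple groups.

The measure needs no density and no Diophantine property, so it may be finitely
supported. For a centered aperiodic walk, $n^{p+k/2}\mu^{n}$ converges to a
measure built from two stationary Radon measures. Here $k$ is the rank and $p$
is the exponent of a cone.

The same method bounds the return probabilities by $\exp(-cn^{1/3})$ on every
connected unimodular Lie group of exponential growth, again without a density.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\mu$ be a probability measure on a Lie group $G$, and let $\mu^n$ be its
$n$-th convolution power. The following problem goes back to the work of
Kawada and It\^o \cite{KI} on compact groups.

\begin{prob}[Local limit problem] \label{prob}
Find constants $c_n$ such that $c_n\mu^n$ converges to a non-zero Radon measure
on $G$, and identify this measure.
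\end{prob}

The difficult case is that of a singular measure, such as the uniform measure
on the generators of a dense subgroup. Stone \cite{Stone} treated $\R^k$.
Varj\'u \cite{Varju} proved a local limit theorem for random isometries acting
on Euclidean space, and B\'enard and Breuillard \cite{BB} treated nilpotent Lie
groups. All of these groups have polynomial growth.

For groups of exponential growth, most of what is known depends on some
regularity of $\mu$. Bougerol \cite{Bou} solved the problem for spread-out
measures on semisimple groups. Kogler \cite{Kog} extended his theorem, on the
symmetric space, to certain finitely supported measures with a spectral gap.
The work closest to ours is that of Le Page and Peign\'e \cite{LP97,LP99}.
They obtained the rate $n^{-3/2}$ on $\R^d\rtimes\R_{>0}$, and treated products
of this group with a vector group, under additional hypotheses on $\mu$,
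notably absolute continuity. For measures with a nice density on a general
amenable Lie group, Varopoulos \cite{Var96,Var99} showed that the return
probability decays either like $\exp(-n^{1/3})$ or polynomially, and related
the polynomial rate to exit times from a cone. His results are upper and lower
bounds.

To our knowledge, Problem \ref{prob} has remained open for general finitely
supported measures already on the group of maps $x\mapsto ax+b$. On triangular
groups of higher rank we know of no general solution even for smooth densities.
The obstacle for singular measures is cancellation: the walk may create a huge
translation and later undo it almost exactly.

We control this with an idea from Perl and Yadin's study of harmonic functions
\cite{PY}. Building on \cite{BE,BBE,BrBu}, they pass to an action by
similarities and take a stationary Radon measure $\omega$ for it. Since
$g\mapsto\omega(g^{-1}.U)$ is a non-negative harmonic function, the walk carries
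a set $B$ into a set $U$ with probability at most $\omega(U)/\omega(B)$. They
apply this to large sets $B$, in order to bound the growth of $\omega$. We apply
it to very small sets $U$, in order to bound the probability of a cancellation.
For recent work on such stationary measures see \cite{ABP,GMX}.

\subsection{Notation}

\subsubsection{Groups of contracting type}
Let $N\neq\{1\}$ be a simply connected nilpotent Lie group, let $M$ be a compact
Lie group, and consider a semidirect product
\[ G=N\rtimes L,\qquad L=\R^k\times M . \]
The \emph{roots} are the real parts of the weights of $\R^k$ on the
complexified Lie algebra of $N$. The action need not be semisimple.
We say that $G$ is of \textbf{contracting type} if the open convex cone
\[ \Cone=\{a\in\R^k:\ \alpha(a)<0\text{ for every root }\alpha\} \]
is non-empty. All the groups listed in the abstract are of this form.

Write $g=b(g)\ell(g)$ with $b(g)\in N$ and $\ell(g)\in L$, and let $a(g)$ be the
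$\R^k$-coordinate of $\ell(g)$. The group acts on $N$ by
$g.x=b(g)\,\ell(g)x\ell(g)^{-1}$.

\subsubsection{Random walks}
Throughout, $\mu$ is a compactly supported probability measure which is
\emph{adapted}, meaning that its support generates a dense subgroup. It is
\begin{itemize}
\item \emph{aperiodic} if no non-trivial unitary character of $G$ is constant
on its support;
\item \emph{centered} if $\int a(g)\,d\mu(g)=0$.
\end{itemize}
Let $g_1,g_2,\dots$ be independent with law $\mu$, and put
\[ X_n=g_1\cdots g_n,\qquad b_n=b(X_n),\qquad \ell_n=\ell(X_n),\qquad
S_n=a(X_n). \]
The law of $g_1^{-1}$ is denoted by $\check\mu$, and objects associated with
$\check\mu$ carry a check. Positive constants $C,c$ may change from line to
line. They may depend on $G$, on $\mu$, and on any fixed compact sets or test
functions.

\subsubsection{The cone}
If $\mu$ is centered then $S_1$ has non-degenerate covariance. We give $\R^k$
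the Euclidean structure in which this covariance is the identity. The measure
$d\ell$ on $L$ is Lebesgue measure times the Haar probability measure of $M$.

Up to a scalar, there is one positive harmonic function $u$ on $\Cone$ which
vanishes on the boundary. It is homogeneous of some degree $p\geq1$. Let
$\lambda$ be the probability density on $\Cone$ proportional to
$u(y)e^{-|y|^2/2}$. We use the same letter for the corresponding measure, and set
\[ c_{\Cone}=2^{p+k/2}\int\lambda(y)^2\,dy . \]
Fix $w$ such that the closed unit ball around $w$ lies in $\Cone$, and define
\[ D(a)=\max_\alpha\frac{\alpha(a)}{|\alpha(w)|},\qquad
H_n=\max_{0\le j\le n}D(S_j). \]
The function $D$ is $1$-Lipschitz. The event $H_n<h$ says that
$hw+S_j\in\Cone$ for all $j\le n$, so $H_n$ measures how far the walk has gone
outside the cone.

\subsection{Main result: the local limit theorem}

\begin{thm} \label{thm:main}
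Let $G$ be of contracting type, and let $\mu$ be compactly supported, adapted,
aperiodic and centered.
\begin{enumerate}
\item There is a non-zero Radon measure $\nu$ on $N$, with $\mu*\nu=\nu$, such
that for all $x\in N$ and $\varphi\in C_c(N)$,
\[ \lim_{n\to\infty}n^{p/2}\,\E[\varphi(X_n.x)]=\int\varphi\,d\nu . \]
\item For all $f\in C_c(G)$,
\[ \lim_{n\to\infty}n^{p+k/2}\int f\,d\mu^n
=c_{\Cone}\iiint f(x\ell y^{-1})\,d\nu(x)\,d\ell\,d\check\nu(y), \]
and the right-hand side defines a non-zero Radon measure on $G$.
\end{enumerate}
\end{thm}

For the similarity group of $\R^d$ we have $k=p=1$, so the exponent in (2) is
$3/2$. For triangular $3\times3$ matrices of determinant one it is $1+\pi/\phi$,
where $-\cos\phi$ is the correlation of $\log|g_{11}/g_{22}|$ and
$\log|g_{22}/g_{33}|$. It can be any number larger than $2$.

The usual exponential change of measure removes the centering assumption.

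\begin{cor} \label{cor}
Let $G$ be of contracting type. Let $\mu$ be compactly supported and aperiodic,
and suppose that its support generates a dense semigroup. Then there are
$\rho\in(0,1]$ and $p\ge1$ such that $\rho^{-n}n^{p+k/2}\mu^n$ converges vaguely
to a non-zero Radon measure.
\end{cor}

\begin{proof}
The support of $S_1$ lies in no half-space $\{\langle\xi,\cdot\rangle\ge0\}$
with $\xi\ne0$. Hence $\xi\mapsto\E e^{\langle\xi,S_1\rangle}$ attains its
minimum $\rho$ at some $\xi_0$. The measure
$\mu_0=\rho^{-1}e^{\langle\xi_0,a\rangle}\mu$ is centered and has the same
support as $\mu$. Since $\mu^n=\rho^ne^{-\langle\xi_0,a\rangle}\mu_0^n$,
Theorem \ref{thm:main} for $\mu_0$ gives the claim and identifies the limit.
\end{proof}

The proof of Theorem \ref{thm:main} has four steps.

The \textbf{first step} bounds the probability of a cancellation. It is here
that the harmonic functions of \cite{PY} are used.

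\begin{lem} \label{lem:cancel}
Let a Lie group $G$ act continuously on a Euclidean space $E$ by similarities,
without a fixed point. Let $e^{\alpha(g)}$ be the ratio of $g$, and suppose that
$\alpha\not\equiv0$ and $\int\alpha\,d\mu=0$. Then for every bounded $B\subset E$
there are $C,c>0$ such that for all $n\ge1$ and $h\ge0$,
\[ \sup_{z\in E}\ \Pr\Big[X_n.z\in B,\ \max_{j\le n}\alpha(X_j)\ge h\Big]
\le Cne^{-ch}. \]
\end{lem}

The proof is in Section \ref{sec:harmonic}. The next three lemmas are stated
under the hypotheses of Theorem \ref{thm:main}.

The \textbf{second step}, in Section \ref{sec:tail}, shows that paths which go
far outside the cone are negligible at the scale of the theorem.

\begin{lem} \label{lem:tail}
Let $x\in N$, and let $B\subset N$ and $K\subset G$ be compact. For $h,n\ge1$,
\begin{align}
\Pr[X_n.x\in B,\ H_n\ge h]&\le Ch^{-1}n^{-p/2}, \label{eq:tail1}\\
\Pr[X_n\in K,\ H_n\ge h]&\le Ch^{-1}n^{-p-k/2}. \label{eq:tail2}
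\end{align}
\end{lem}

The \textbf{third step}, in Section \ref{sec:one}, deals with the remaining
paths. These move deep into the cone, where $b_n$ stabilizes.

\begin{lem} \label{lem:one}
For each $h\ge1$ there is a finite measure $\nu_h$ on $N$ such that
\[ n^{p/2}\,\Pr\big[(b_n,S_n/\sqrt n)\in\cdot\ ,\ H_n<h\big]
\longrightarrow\nu_h\otimes\lambda \]
weakly. The same holds with $X_n.x$ in place of $b_n$, for any $x\in N$.
The measures $\nu_h$ increase with $h$, and are non-zero for large $h$.
\end{lem}

The \textbf{fourth step}, in Section \ref{sec:two}, joins a path of the walk
to a path of the reversed walk.

\begin{lem} \label{lem:two}
For $f\in C_c(G)$ put
$\Theta_h(f)=\iiint f(x\ell y^{-1})\,d\nu_h(x)\,d\ell\,d\check\nu_h(y)$.
Then for all $h\ge1$,
\[ \limsup_{n\to\infty}\big|n^{p+k/2}\,\E f(X_n)-c_{\Cone}\Theta_h(f)\big|
\le Ch^{-1}. \]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
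Let $\nu$ be the increasing limit of the measures $\nu_h$, and take
$\varphi\ge0$. By Lemma \ref{lem:one} and \eqref{eq:tail1}, every limit point
of $n^{p/2}\E\varphi(X_n.x)$ is within $C/h$ of the finite number
$\nu_h(\varphi)$. So the sequence is bounded, and letting $h\to\infty$ shows
that it converges to $\nu(\varphi)<\infty$. Applying this to the compactly
supported function $y\mapsto\int\varphi(g.y)\,d\mu(g)$ gives $\mu*\nu=\nu$.
This proves (1).

Part (2) follows in the same way from Lemma \ref{lem:two} and monotone
convergence. Note that $\Theta_h(f)$ is finite, because only $\ell$ in the
projection of the support of $f$ contribute.
\end{proof}

\begin{rem}
The limit in (2) is fixed by convolution with $\mu$ on both sides. The modular
function of $G$ is the exponential of a non-zero linear form in $a$, so by
Jensen's inequality neither a left nor a right Haar measure has this property.
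Thus centered walks on dense subgroups of these groups satisfy a ratio limit
theorem, but do not equidistribute with respect to Haar measure.
\end{rem}

\subsection{Stretched exponential decay}

Lemma \ref{lem:cancel} also applies on the other side of Varopoulos' dichotomy.
Let $G$ be a connected amenable Lie group. Its roots are the homomorphisms
$g\mapsto\frac1{\dim E}\log|\det\Ad(g)_E|$, where $E$ runs over the irreducible
subquotients of the adjoint representation. Following \cite{Var96}, $G$
satisfies \emph{condition (C)} if $0$ is a convex combination of non-zero roots.

\begin{thm} \label{thm:C}
Let $G$ be a connected Lie group. Assume either that $G$ is amenable and
satisfies condition (C), or that $G$ is unimodular of exponential growth.
Then for every compactly supported adapted $\mu$ and every compact $K\subset G$,
\[ \mu^n(K)\le C\exp(-cn^{1/3}). \]
\end{thm}

For measures with a nice density this is classical \cite{HSC,Var96}. The
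finitely supported case does not follow from the corresponding theorem for
discrete groups, since $K$ may contain infinitely many points of the subgroup
generated by the support. The proof is in Section \ref{sec:C}.

\subsection{Further questions}

Problem \ref{prob} remains open for general Lie groups. In our argument, the
special form of $L$ is needed mainly for the local limit theorem on $L$ itself.
In view of \cite{BB}, this suggests the following.

\begin{ques}
Does Theorem \ref{thm:main} extend to $N\rtimes L$ with $L$ of polynomial
growth, when $k$ is replaced by the degree of growth of $L$?
\end{ques}

We have made no attempt to weaken the assumption of compact support.

\begin{ques}
Which moments of $\mu$ are needed in Theorem \ref{thm:main}?
\end{ques}

\section{Harmonic functions and cancellation}
\label{sec:harmonic}

\subsection{Stationary measure of small balls}

Write $r(g)$ for the ratio of a similarity $g$. The measure in the next lemma
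is the one constructed by Babillot, Bougerol and \'Elie \cite{BBE}. What we need
is a bound on small balls which is uniform in the center. The corresponding
regularity for contracting walks is well known, see for instance \cite{AG}, and
we include a direct argument for it.

\begin{lem} \label{lem:holder}
Let $\sigma$ be a compactly supported probability measure on the similarities
of $E$, whose support has no common fixed point. Suppose that $\log r$ has mean
zero and is not almost surely zero. Then there are $\theta>0$ and a non-zero
measure $\omega$ on $E$ such that $\sigma*\omega=\omega$ and
\[ \omega(B(x,t))\le Ct^\theta\qquad\text{for all }x\in E,\ t>0. \]
\end{lem}

\begin{proof}
Let $s_1,s_2,\dots$ be independent with law $\sigma$. Put
\[ U_j=s_j\cdots s_1,\qquad \tau=\min\{j\ge1:r(U_j)<1\},\qquad Y=U_\tau . \]
Then $r_0\le r(Y)<1$ for a constant $r_0>0$. Since
$r(s_\tau\cdots s_{j+1})\le1$ for $j\le\tau$, we have $|Y.0|\le C\tau$.
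Also $\Pr[\tau>t]\le Ct^{-1/2}$ (see \cite[Ch.~XII]{Fel}), so
$\E|Y.0|^{1/4}<\infty$.

Let $Y_1,Y_2,\dots$ be independent copies of $Y$. As $\E\, r(Y)^{1/4}<1$, the
limits
\[ Z_j=\lim_{i\to\infty}Y_{j+1}\cdots Y_i.0 \]
exist a.s. Their common law $\eta$ has a finite moment of order $1/4$, and
$\eta=\E[Y_*\eta]$.

\textbf{Step I.} We show that $\eta$ has no atoms. Otherwise the finite set of
atoms of largest mass is a.s.\ preserved by $Y$. Since $Y$ is a strict
contraction, this set is a single point $x_0$. It follows that $U_n$ fixes $x_0$
whenever $r(U_n)$ is a strict record minimum, because $U_n$ is then a product of
copies of $Y$. Almost surely there is such a time $n\ge2$. It is also a record
time for the sequence $s_2,s_3,\dots$, so $U_ns_1^{-1}$ fixes $x_0$ too. Thus
$s_1.x_0=x_0$ a.s., a contradiction.

\textbf{Step II.} We show that $\eta(B(x,t))\le Ct^\theta$.
Let $\Phi(z)=1+|z|^{1/4}$. There are $\kappa<1<C_0$ and $R$ such that
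$\E\Phi(Y.z)\le\kappa\Phi(z)$ for $|z|>R$, and $\E\Phi(Y.z)\le C_0\Phi(z)$ for
all $z$. The sequence $Z_m,Z_{m-1},\dots,Z_0$ is a Markov chain, with
$Z_{j-1}=Y_j.Z_j$. So the number $I_m=\#\{1\le j\le m:|Z_j|\le R\}$ satisfies
\[ \E\big[\kappa^{-(m-I_m)}C_0^{-I_m}\big]\le\E\Phi(Z_m)\le C . \]
Hence $\Pr[I_m\le\delta m]\le Ce^{-cm}$ for some $\delta>0$.

Next consider the Markov chain $x_j=(Y_1\cdots Y_j)^{-1}.x$. It satisfies
\[ |x_j|=|x-Y_1\cdots Y_j.0|\,/\,r(Y_1\cdots Y_j). \]
By Step I, there is $\eps>0$ with $\Pr[|Z_0-x|\le2\eps]\le1/4$ for all $x$.
Moreover $Y_1\cdots Y_j.0\to Z_0$ and $r(Y_1\cdots Y_j)\to0$ a.s.
So there is $j_0$, independent of $x$, such that with probability at least $1/2$
we have $|x_j|>R+1$ for all $j\ge j_0$. By the strong Markov property, the number
of $j$ with $|x_j|\le R+1$ exceeds $ij_0$ with probability at most $2^{-i}$.

If $|Z_0-x|\le r_0^m$, then $|Z_j-x_j|\le1$ for all $j\le m$, and this number is
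at least $I_m$. Therefore $\eta(B(x,r_0^m))\le Ce^{-cm}$, which is the claim.

\textbf{Conclusion.} Put $\omega=\E\sum_{j=0}^{\tau-1}(U_j)_*\eta$. Then
$\sigma*\omega=\E\sum_{j=1}^{\tau}(U_j)_*\eta=\omega$. By Step II,
\[ \omega(B(x,t))\le Ct^\theta\ \E\sum_{j<\tau}r(U_j)^{-\theta}. \]
By the duality lemma \cite[XII.2]{Fel}, the last expectation equals
$\sum_{i\ge0}(\E e^{-\theta\chi})^i$, where $\chi\ge0$ is the first weak
ascending ladder height of $\log r(U_j)$. This sum is finite, since $\chi$ is
not a.s.\ zero.
\end{proof}

\subsection{The probability of a cancellation}

\begin{proof}[Proof of Lemma \ref{lem:cancel}]
Since $\mu$ is adapted, Lemma \ref{lem:holder} applies to the image of
$\check\mu$ in the similarity group. Let $\omega$ be the resulting measure.
We may enlarge $B$ to a ball with $\omega(B)>0$.

For any ball $U$, the function $g\mapsto\omega(g^{-1}.U)$ is
$\check\mu$-harmonic. As $X_j^{-1}$ has law $\check\mu^j$, we obtain the
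inequality of \cite{PY} at the deterministic time $j$:
\begin{equation} \label{eq:PY}
\omega(B)\,\Pr[X_j^{-1}.B\subset U]\le\E\,\omega(X_j.U)=\omega(U).
\end{equation}

Fix $j\le n$, and let $y=g_{j+1}\cdots g_n.z$. This point is independent of
$X_j$. If $X_n.z\in B$ and $\alpha(X_j)\ge h$, then $X_j^{-1}.B$ contains $y$
and has diameter less than $Ce^{-h}$. Condition on $y$, and apply \eqref{eq:PY}
with $U=B(y,Ce^{-h})$. The probability of this event is at most
$Ce^{-\theta h}$. Now sum over $j$.
\end{proof}

Let $G$ be of contracting type and $\mu$ centered. Every root is a sum of roots
of $N/[N,N]$, so the maximum defining $D$ may be taken over the latter.
The vector space $N/[N,N]$ is a direct sum of $L$-invariant subspaces, one for
each of its roots $\alpha$. Let $E_\alpha$ be an irreducible quotient of the
subspace belonging to $\alpha$.

By Schur's lemma, $a\in\R^k$ acts on $E_\alpha$ as $e^{\alpha(a)}$ times an
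element of norm one in the commutant, which is a division algebra. So, for a
suitable inner product, $L$ acts by similarities of ratio $e^\alpha$. The action
of $G$ on $N$ descends to $E_\alpha$, where $N$ acts transitively by translations.
Applying Lemma \ref{lem:cancel} to each $E_\alpha$ gives, for compact
$B\subset N$,
\begin{equation} \label{eq:cancel}
\sup_{z\in N}\ \Pr[X_n.z\in B,\ H_n\ge h]\le Cne^{-ch}.
\end{equation}

\subsection{From Lie groups to similarities}
\label{sec:C}

The following reduction is in the spirit of \cite{BE,PY}, except that we need
several similarity actions at once.

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $G$ is not amenable, convolution by an adapted measure has spectral radius
less than $1$ on $L^2(G)$ \cite{DG}, and $\mu^n(K)$ decays exponentially.
So assume that $G$ is amenable.

Let $\n$ be the nilradical of the Lie algebra $\g$. Then $\g/\n$ is the direct
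sum of its center $\mathfrak z$ and a compact semisimple algebra, and the roots
of $\g/\n$ vanish. The action of $\g$ on $W=\n/[\n,\n]$ factors through $\g/\n$.
As above, $W$ splits according to the real parts of the weights of
$\mathfrak z$, and $G$ acts on each irreducible subquotient by similarities.
In particular, each root $\alpha$ of $W$ occurs on an irreducible quotient
$E=\n/\n'$.

Suppose $\alpha\ne0$, and choose $\zeta\in\mathfrak z$ with
$d\alpha(\zeta)\ne0$. The preimage of $\zeta$ in $\g/\n'$ is an affine space over
$E$, on which $\Ad G$ acts by similarities of ratio $e^\alpha$. For $y\in\n$, the
element $\exp y$ acts on it as the translation by $[y,\zeta]$. Since $\zeta$ acts
invertibly on $E$, there is no fixed point.

The quotients of the lower central series of $\n$ are quotients of tensor powers
of $W$. So every non-zero root of $G$ is a sum of non-zero roots of $W$.
If all roots vanish, then all eigenvalues of $\Ad G$ have modulus one, and $G$
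has polynomial growth \cite{Gui,Jen}. If $G$ is unimodular, its roots, counted
with dimension, sum to zero. Hence under either hypothesis there are non-zero
roots $\alpha_1,\dots,\alpha_m$ of $W$, with $m\ge1$, and numbers $t_i>0$ such
that $\sum t_i\alpha_i=0$.

If some $\int\alpha_i\,d\mu\ne0$, then $\mu^n(K)$ decays exponentially by
Hoeffding's inequality. Otherwise Lemma \ref{lem:cancel} applies to each
$\alpha_i$. If $\alpha_i(X_j)<h$ for all $i$ and all $j\le n$, then the
non-degenerate walk $\alpha_1(X_j)$ stays in $[-Ch,Ch]$ for $n$ steps.
For $h\ge1$ this has probability at most $Ce^{-cn/h^2}$. Thus
\[ \mu^n(K)\le Cne^{-ch}+Ce^{-cn/h^2}, \]
and we take $h=n^{1/3}$.
\end{proof}

\section{The walk in the cone}

From now on the hypotheses of Theorem \ref{thm:main} are in force. They hold for
$\check\mu$ as well, with the same $p$ and $\lambda$.

\subsection{Survival and distance from the boundary}

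For $x\in\Cone$ let $\tau_x=\min\{n:x+S_n\notin\Cone\}$. We use the following
result of Denisov and Wachtel. It applies to centered walks with bounded steps
and identity covariance, in any proper open convex cone. For $k=1$ it is classical.

\begin{thm}[{\cite[Theorems 1 and 3]{DW15}, \cite{DW19}}] \label{thm:DW}
There is a function $v:\Cone\to[0,\infty)$, with $v(hw)>0$ for large $h$, such
that for every $x\in\Cone$ and every bounded continuous $\psi$,
\[ n^{p/2}\,\E\big[\psi\big((x+S_n)/\sqrt n\big);\ \tau_x>n\big]
\longrightarrow v(x)\int\psi\,d\lambda . \]
\end{thm}

We also use Esseen's concentration inequality \cite{Ess},
\begin{equation} \label{eq:conc}
\sup_y\Pr[|S_n-y|\le R]\le C(1+R)^kn^{-k/2},
\end{equation}
and its one-dimensional version for the walks $\alpha(S_n)$. Finally, each of
these one-dimensional walks stays below $y\ge0$ for $m$ steps with probability
at most $C(1+y)/\sqrt m$.

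Define the event
\[ \Good(t,n)=\{D(S_j)\le-j^{1/4}\text{ for all }t\le j\le n\}. \]

\begin{lem} \label{lem:cone}
For $x\in\Cone$, $h\ge1$ and $1\le t\le n$,
\begin{align}
\Pr[\tau_x>n]&\le C(1+|x|)^pn^{-p/2}, \label{eq:surv}\\
\Pr[H_n<h,\ \Good(t,n)^c]&\le Ch^{2p+1}t^{-1/9}n^{-p/2}. \label{eq:repel}
\end{align}
In particular, $\Pr[H_n<h]\le Ch^pn^{-p/2}$.
\end{lem}

\begin{proof}
Fix $x_0$ with $v(x_0)>0$. By Theorem \ref{thm:DW}, for all large $s$,
\[ \Pr[\tau_{x_0}>s,\ x_0+S_s\in\sqrt s\,w+\Cone]\ge cs^{-p/2}. \]
If $|x|\le\sqrt s$ then $\sqrt s\,w+\Cone\subset x+\Cone$. By convexity,
$\tau_y\ge\tau_x$ for $y\in x+\Cone$. The Markov property gives
\[ cs^{-p/2}\,\Pr[\tau_x>n]\le\Pr[\tau_{x_0}>n+s]\le Cn^{-p/2}. \]
Taking $s$ of order $(1+|x|)^2$ proves \eqref{eq:surv}.

For \eqref{eq:repel} we may assume that $n$ is large. For each
$s\in\{t,2t,4t,\dots\}$ with $s\le n$, let $T$ be the first $j\ge s$ such that
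$D(S_j)>-(2s)^{1/4}$. It suffices to show that
\begin{equation} \label{eq:dyadic}
\Pr[H_n<h,\ T\le\min(2s,n)]\le Ch^{2p+1}s^{-1/9}n^{-p/2}.
\end{equation}
Consider a root which attains the maximum in $D(S_T)$. The one-dimensional
bound shows that, given the past at time $T$, the process $D(S_j)$ stays below
$h$ for $m$ further steps with probability at most $Chs^{1/4}m^{-1/2}$.

Suppose first that $6s\le n$. With $m=s$ we get
\[ \Pr[H_{3s}<h,\ T\le2s]\le Ch^{p+1}s^{-p/2-1/4}. \]
By \eqref{eq:surv}, surviving from time $3s$ to time $n$ has conditional
probability at most $C(h+|S_{3s}|)^pn^{-p/2}$. We always have $|S_{3s}|\le Cs$,
and $|S_{3s}|\le\sqrt s\log(2s)$ outside an event of probability
$Ce^{-c\log^2(2s)}$. This gives \eqref{eq:dyadic}.

Now suppose that $6s>n$, and let $m=\lceil n^{3/4}\rceil$. The part of the event
with $T\le n-m$ has probability at most $Ch^{p+1}n^{-p/2-1/8}$. Let
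$n-m<T\le n$. Outside an event of probability $Ce^{-c\log^2n}$, the walk moves
by at most $n^{3/8}\log n$ during its last $m$ steps. In that case
\[ -2n^{3/8}\log n\le D(S_n)<h . \]
Given the first $\lfloor n/2\rfloor$ steps, this has probability at most
$Chn^{-1/8}\log n$, by one-dimensional concentration. Multiplying by
$\Pr[H_{\lfloor n/2\rfloor}<h]$ gives \eqref{eq:dyadic} again.
\end{proof}

\subsection{Paths that leave the cone}
\label{sec:tail}

For fixed $n$, we realize the $\check\mu$-walk as
$\check X_j=g_n^{-1}\cdots g_{n-j+1}^{-1}$, for $j\le n$. Then
$\check X_n=X_n^{-1}$ and $\check S_j=S_{n-j}-S_n$.

Suppose that an event $F$ depends on the first $m_1$ steps, an event $F'$ depends
on the last $m_2$ steps, and $m_1+m_2<n$. Applying \eqref{eq:conc} to the steps
in between gives
\begin{equation} \label{eq:three}
\Pr[F,\ F',\ |S_n|\le R]\le C(1+R)^k(n-m_1-m_2)^{-k/2}\,\Pr[F]\,\Pr[F'].
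\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
By summing over $h,2h,4h,\dots$, we may replace the condition $H_n\ge h$ by
$h\le H_n<2h$. Let $t=\lceil h^{9(3p+2)}\rceil$. If $n<8t$, both estimates follow
from \eqref{eq:cancel}, because $X_n\in K$ implies $X_n.1\in b(K)$.
So assume that $n\ge8t$.

We start with \eqref{eq:tail1}. By \eqref{eq:repel}, the complement of
$\Good(t,n)$ contributes at most $Ch^{-1}n^{-p/2}$. On $\Good(t,n)$ we must have
$H_t\ge h$. We also have $D(S_j-S_t)<Ct$ for $t\le j\le n$. This last event
depends only on $g_{t+1},\dots,g_n$, and has probability at most $Ct^pn^{-p/2}$.
Condition on these steps, and apply \eqref{eq:cancel} at time $t$ with
$z=g_{t+1}\cdots g_n.x$. The total is at most $Ct^{p+1}e^{-ch}n^{-p/2}$, which
proves \eqref{eq:tail1}.

For \eqref{eq:tail2}, choose $R$ with $|a|\le R$ on $K$. On our event,
$|D(\check S_j)-D(S_{n-j})|\le R$ for all $j$, and so $\check H_n<2h+R$.
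If $h\le2R$, apply \eqref{eq:three} and \eqref{eq:surv} to the first and last
$\lfloor n/4\rfloor$ steps. We may therefore assume that $h>2R$.

Let $m=\lfloor n/2\rfloor$. The contribution of $\Good(t,m)^c$ is bounded by
\eqref{eq:three}, with
\[ F=\{H_m<2h\}\cap\Good(t,m)^c,\qquad
F'=\{\check H_{\lfloor n/4\rfloor}<2h+R\}. \]
By Lemma \ref{lem:cone} it is at most
$Ch^{3p+1}t^{-1/9}n^{-p-k/2}\le Ch^{-1}n^{-p-k/2}$.
The same bound holds for $\check\Good(t,n-m)^c$.

If both good events occur, then $D(S_j)\le R$ for $t\le j\le n-t$. So
$H_t\ge h$ or $\check H_t\ge h/2$. Consider the first case. The steps
$g_{t+1},\dots,g_n$ satisfy
\[ \max_{t\le j\le n}D(S_j-S_t)<Ct,\qquad \check H_{n-t}<Ct,\qquad
|S_n-S_t|\le Ct . \]
By \eqref{eq:three} and \eqref{eq:surv}, this has probability at most
$Ct^{2p+k}n^{-p-k/2}$. Given these steps, \eqref{eq:cancel} with
$z=g_{t+1}\cdots g_n.1$ and $B=b(K)$ provides a further factor $Cte^{-ch}$.
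The second case is the same, with $\check\mu$, $K^{-1}$ and $h/2$ in place of
$\mu$, $K$ and $h$. Since $t$ is polynomial in $h$, this proves \eqref{eq:tail2}.
\end{proof}

\section{The limit measure}

The idea that only the two ends of the path determine the $N$-coordinate is
taken from the rank one case \cite{LP97}. The use of a short middle segment to
obtain a local statement is as in \cite{DW15}.

\subsection{One end of the path}
\label{sec:one}

Fix a left-invariant Riemannian metric $d$ on $N$. When $D(a(\ell))\le0$, the
norm of $\Ad\ell$ on the Lie algebra of $N$ is at most
$C(1+|a(\ell)|)^{\dim N}e^{cD(a(\ell))}$. Hence, uniformly for $x$ in a compact set,
\begin{equation} \label{eq:contract}
D(S_j)\le-j^{1/4}\quad\Longrightarrow\quad
d(b_j,X_j.x)\le Cj^{\dim N}e^{-cj^{1/4}} .
\end{equation}
Since $b_{j+1}=X_j.b(g_{j+1})$, there is a deterministic sequence
$\delta_t\to0$ such that
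\begin{equation} \label{eq:stable}
d(b_t,b_n)\le\delta_t\qquad\text{on }\Good(t,n).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:one}]
Let $Q_n$ be the finite measure in the statement, and let $Q_{n,t}$ be defined in
the same way with $b_t$ in place of $b_n$. Apply the Markov property at time $t$
and Theorem \ref{thm:DW}, with \eqref{eq:surv} for domination. For fixed $t$ we
get $Q_{n,t}\to\nu_{h,t}\otimes\lambda$ weakly, where
\[ \nu_{h,t}(\varphi)=\E[\varphi(b_t)\,v(hw+S_t);\ H_t<h]. \]

By Lemma \ref{lem:cone} and \eqref{eq:stable}, the bounded-Lipschitz distance
between $Q_n$ and $Q_{n,t}$ is at most $Ch^{2p+1}(\delta_t+t^{-1/9})$, for all
$n\ge t$. This distance is complete on finite positive measures, and it metrizes
weak convergence. So $Q_n$ converges, and its limit is
$\lim_t\nu_{h,t}\otimes\lambda=:\nu_h\otimes\lambda$.

The limit does not change if $b_n$ is replaced by $X_n.x$, by \eqref{eq:contract}
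and by \eqref{eq:repel} with $t=n$. The measures $\nu_h$ increase because the
events $\{H_n<h\}$ do. The total mass of $\nu_h$ is $v(hw)$.
\end{proof}

\subsection{Joining the two ends}
\label{sec:two}

We need a standard extension of Stone's theorem \cite{Stone}. Let $\gamma$ be the
standard Gaussian density on $\R^k$.

\begin{lem} \label{lem:stone}
For $\Psi\in C_c(L)$,
\[ \sup_{\ell',\ell''\in L}\Big|n^{k/2}\,\E\Psi(\ell'\ell_n\ell'')
-\gamma\Big(\frac{a(\ell')+a(\ell'')}{\sqrt n}\Big)\int\Psi\,d\ell\Big|
\longrightarrow0 . \]
The convergence is uniform over bounded equicontinuous families of functions
with a common compact support.
\end{lem}

\begin{proof}
By \eqref{eq:conc}, changing $\Psi$ by at most $\eps(1+|a|)^{-k-1}$ changes both
terms by at most $C\eps$. This gives the uniformity. By the Peter--Weyl theorem
and smoothing, it also reduces the lemma to the entries of functions
$\varphi\otimes\pi$. Here $\pi$ is an irreducible unitary representation of $M$,
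and $\varphi$ is a Schwartz function on $\R^k$ with $\hat\varphi$ compactly
supported.

Put $T(\xi)=\E[e^{i\langle\xi,S_1\rangle}\pi(\ell_1)]$. By Fourier inversion,
the expectation in question is
\[ (2\pi)^{-k}\int\hat\varphi(\xi)\,e^{i\langle\xi,a(\ell')+a(\ell'')\rangle}
\,\pi(\ell')\,T(\xi)^n\,\pi(\ell'')\,d\xi . \]
Suppose that $T(\xi)$ has an eigenvalue of modulus one. By strict convexity, all
the unitary operators being averaged act on the eigenvector by this eigenvalue.
As $\mu$ is adapted, $\pi$ is then one-dimensional. As $\mu$ is aperiodic,
$\xi=0$ and $\pi$ is trivial.

So the integral is exponentially small, except for the contribution of a
neighborhood of $\xi=0$ when $\pi$ is trivial. There
$T(\xi)=1-|\xi|^2/2+O(|\xi|^3)$, and rescaling $\xi$ by $\sqrt n$ yields the
Gaussian term, uniformly in $\ell'$ and $\ell''$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two}]
Let $K$ be the support of $f$, and choose $R$ with $|a|\le R$ on $K$.
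Fix $h$ and $\eps\in(0,1/2)$. Put
\[ s=\tfrac{1-\eps}2,\qquad m=\lfloor sn\rfloor,\qquad
F=\{H_m<h,\ \check H_m<h\}. \]
By \eqref{eq:tail2} for $\mu$ and $\check\mu$,
\begin{equation} \label{eq:A}
n^{p+k/2}\,\E[|f(X_n)|;F^c]\le Ch^{-1},
\end{equation}
with $C$ independent of $\eps$. We have $X_n=b_{n-m}\ell_n\check b_m^{-1}$,
and we compare this with $X_n'=b_m\ell_n\check b_m^{-1}$.

\textbf{Step I.} We find the asymptotics for $X_n'$.
Condition on the first $m$ and the last $m$ steps. Then
$\ell_n=\ell_m\,\ell^*\,\check\ell_m^{-1}$, where $\ell^*$ has the law of
$\ell_{n-2m}$. Apply Lemma \ref{lem:stone} to the functions
$\ell\mapsto f(x\ell y^{-1})$. The error tends to zero uniformly for $x,y$ in
compact sets, and it is bounded for all $x,y$ by \eqref{eq:conc}. The two ends
are independent, so Lemma \ref{lem:one} for $\mu$ and $\check\mu$ gives
\begin{equation} \label{eq:B}
n^{p+k/2}\,\E[f(X_n');F]\longrightarrow c(\eps)\,\Theta_h(f),
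\end{equation}
where
\[ c(\eps)=s^{-p}\eps^{-k/2}\iint\gamma\big(\sqrt{s/\eps}\,(y-y')\big)
\lambda(y)\lambda(y')\,dy\,dy' . \]
Note that $c(\eps)\to c_{\Cone}$ as $\eps\to0$.

\textbf{Step II.} Let $A$ be the event that $D(S_j)>-n^{1/4}$ for some
$m\le j\le n-m$. We claim that
\begin{equation} \label{eq:C}
\lim_{\eps\to0}\limsup_{n\to\infty}\ n^{p+k/2}\,\Pr[A,\ F,\ |S_n|\le R]=0 .
\end{equation}
For large $n$, the event $A$ implies that
\[ D(S_m)\ge-2\eps^{1/4}\sqrt n\qquad\text{or}\qquad
\max_{m\le j\le n-m}|S_j-S_m|\ge\eps^{1/4}\sqrt n . \]

For the first alternative, repeat Step I with a non-negative function in $C_c(L)$
which equals $1$ on $\{|a|\le R\}$. Since the density $\lambda$ is bounded, the
upper limit is at most $C_h\,\lambda\{D\ge-5\eps^{1/4}\}$. This tends to zero
with $\eps$.

In the second alternative, the walk moves by at least $\frac12\eps^{1/4}\sqrt n$
within one of the two halves of the middle segment. Apply Hoeffding's maximal
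inequality to that half and \eqref{eq:conc} to the other half. Since
$\Pr[F]\le C_hn^{-p}$, the upper limit is at most
$C_h\,\eps^{-k/2}e^{-c/\sqrt\eps}$. This proves \eqref{eq:C}.

\textbf{Conclusion.} Outside $A$, the event $\Good(m,n-m)$ occurs, so
$d(b_m,b_{n-m})\le\delta_m$ by \eqref{eq:stable}. Now
$X_n=b_{n-m}b_m^{-1}X_n'$. Hence $f(X_n)-f(X_n')\to0$ uniformly on $A^c$, as long
as $b_m$ stays in a fixed compact set. Both terms vanish unless $|S_n|\le R$.
By \eqref{eq:three} and the tightness given by Lemma \ref{lem:one}, for fixed
$\eps$ we obtain
\[ n^{p+k/2}\,\E\big[|f(X_n)-f(X_n')|;\ F\cap A^c\big]\longrightarrow0 . \]
Combine this with \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C}, and let
$\eps\to0$.
\end{proof}

\end{document}
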